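\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\tH}{\widetilde{H}}

\title{Integral Homology of Weighted Complete Intersections and Their Links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the integral homology of the link of every weighted homogeneous isolated complete intersection singularity, by a closed formula in the weights and the degrees. We then determine the integral cohomology groups of every quasi-smooth complete intersection in a weighted projective space. In codimension one, the first formula is the one conjectured by Orlik in \cite{Orl72}.
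\end{abstract}

\maketitle

\section{Introduction}

A weighted homogeneous isolated singularity gives rise to two compact spaces. One is its link, a manifold with a circle action, and the other is the orbit space of this action, a projective variety with cyclic quotient singularities. Complete intersections of this kind supply many of the standard examples of exotic spheres, Sasakian manifolds and Fano varieties. Their topology depends only on the weights and the degrees, and it is an old problem to read off the integral homology from these numbers.

\subsection{Links and Weighted Complete Intersections}

Fix positive integers $w_1,\dots,w_N$ and $d_1,\dots,d_c$. Let $\CC^*$ act on $V=\CC^N$ with weights $w_i$ and on $W=\CC^c$ with weights $d_j$. By a \emph{quasi-smooth system} we mean an equivariant polynomial map $f\colon V\to W$ whose differential is surjective at every nonzero point of $X=f^{-1}(0)$. We put
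\[
n=N-c,\qquad L=X\cap S^{2N-1},\qquad Y=L/S^1\subset \PP(w_1,\dots,w_N).
\]
For $n\ge 1$ the link $L$ is a closed oriented manifold of dimension $2n-1$, and $Y$ has complex dimension $n-1$. Hamm \cite{Ham71} proved that $L$ is $(n-2)$-connected. Hence all the homology of $L$ is determined by $H_{n-1}(L,\ZZ)$. We denote by $b$ the rank of $\tH_{n-1}(L,\ZZ)$. Let us review what is known.

\textbf{(Rational homology)} The rational cohomology of $Y$ is that of $\PP^{n-1}$, with an additional summand $\QQ^b$ in degree $n-1$, see \cite{Dol82} and \cite[Appendix B]{Dim92}. The number $b$ is found from an Euler characteristic. For $c=1$ this is the formula of Milnor and Orlik \cite{MO70}. The problem is therefore the torsion.

\textbf{(Hypersurface links)} For $c=1$, Orlik \cite[Conjecture 3.2]{Orl72} proposed a formula for the torsion of $H_{n-1}(L,\ZZ)$, as a consequence of a conjecture on the integral monodromy. Randell \cite{Ran75} proved the formula for Brieskorn polynomials. Hertling and Mase \cite{HM22}, building on \cite{OR77}, proved it for all sums of polynomials of chain type and cycle type. The general case is still quoted as a conjecture in recent work on Sasaki--Einstein manifolds \cite{CL26, JKPW26}.

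\textbf{(Complete intersection links)} For complete intersections of Brieskorn type, Hamm \cite{Ham72} studied when the link is a homotopy sphere, and Randell \cite{Ran75} computed its homology. Links of dimension $3$ and $5$ can be treated as Seifert bundles, see \cite{OW71} and \cite{Kol05}. We know of no formula, even a conjectural one, for arbitrary equations in higher dimension.

\textbf{(Orbit spaces)} Kawasaki \cite{Kaw73} showed that a weighted projective space has torsion free cohomology. The same holds for a smooth complete intersection in $\PP^{N-1}$, by the Lefschetz theorem. It fails for weighted complete intersections, and to our knowledge their torsion has not been determined in general.

We solve the problem for both $L$ and $Y$, with no restriction on the weights or the equations. For an integer $a\ge 1$, put
\[
n_a=\#\{i : a\mid w_i\}-\#\{j : a\mid d_j\}.
\]
The variables and the equations whose weights are divisible by $a$ form again a quasi-smooth system. If $n_a\ge 1$, we write $b_a$ for its invariant $b$. Proposition \ref{proposition: betti} expresses $b_a$ in terms of the weights and the degrees.

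The letter $q$ will always denote a prime power greater than $1$, and $p(q)$ the prime dividing it. For $m\ge 1$ and $j\ge 1$ we define
\[
\delta=\prod_{n_q<0}p(q)^{-n_q},\qquad
e_{m,j}=\prod_{\substack{1\le n_q<m,\ b_q\ge j\\ n_q\equiv m \bmod 2}}p(q),\qquad
s_m=\prod_{1\le n_q<m}p(q)^{\min\left(\left\lfloor\frac{m-n_q}{2}\right\rfloor,\ \left\lceil\frac{n_q}{2}\right\rceil\right)}.
\]
These are finite products over $q$. Put $\delta_m=\delta$ for $m$ odd and $\delta_m=1$ for $m$ even, and define the finite group
\[
G_m=\ZZ/(\delta_m e_{m,1})\oplus \ZZ/(e_{m,2})\oplus \ZZ/(e_{m,3})\oplus\cdots.
\]

\begin{thm}[Main Theorem]
\label{theorem: main}
Let $f$ be a quasi-smooth system with $n\ge 2$.
\begin{enumerate}[(i)]
\item We have $H_{n-1}(L,\ZZ)\cong \ZZ^b\oplus G_{n+1}$.
\item The torsion subgroup of $H^m(Y,\ZZ)$ is isomorphic to $G_m/s_mG_m$ for $1\le m\le n-1$, and it is zero for $m\ge n$.
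\end{enumerate}
\end{thm}

Since the Betti numbers of $Y$ are known, part (ii) gives all the groups $H^m(Y,\ZZ)$. In particular, the torsion in degree $m\le n-1$ is governed by the loci with nontrivial stabilizers which have complex dimension at most $m-3$.

\begin{rmk}
For $c=1$, part (i) is Orlik's formula, see Corollary \ref{corollary: orlik}. We do not treat his stronger conjecture on the integral monodromy, nor do we compute the linking form of $L$ or the cup product of $Y$.
\end{rmk}

\subsection{Structure of the Proof}

A hypersurface link is usually studied through the Wang sequence of the Milnor fibration. For $c\ge 2$ the complement of $L$ in the sphere does not fiber over a circle. We work instead with the circle action and the equivariant map
\[
f\colon V\setminus X\longrightarrow W\setminus 0.
\]
The relative cohomology of this map lies in two consecutive degrees, so its equivariant cohomology can be computed without any extension problem. The same holds for the fixed points of a finite subgroup, as long as the fixed part of $L$ is not empty.

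To be precise, suppose $n\ge 1$. For $n\ge 2$ put $P=H^{n-1}(L,\ZZ)$ and $M=H^n(L,\ZZ)$. For $n=1$ put $P=H^0(L,\ZZ)/\ZZ\cdot 1$, and let $M\subset H^1(L,\ZZ)$ be the kernel of evaluation on $[L]$. Then $P$ is free of rank $b$. Integration along the orbits gives a homomorphism $\sigma\colon M\to P$, which is recalled in Section \ref{section: circle}. We put
\[
D^m=\begin{cases}\Ker\sigma & \text{if } m\equiv n+1 \bmod 2,\\ \Coker\sigma & \text{if } m\equiv n \bmod 2.\end{cases}
\]

\begin{prop}
\label{proposition: sweep}
For a quasi-smooth system with $n\ge 1$, we have $\Ker\sigma=\Tors M$, and $D^m\cong G_m$ for all $m\ge n+1$.
\end{prop}

The kernel and the cokernel have to be computed together, because they are exchanged when we pass to a fixed locus of odd complex codimension. The passage itself is an instance of the localization principle of Smith, Borel \cite{Bor60} and Quillen \cite{Qui71}. For the orbit space we also need the following:

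\begin{prop}
\label{proposition: upper}
For a quasi-smooth system with $n\ge 1$ and for $m\ge n$, the group $H^m(Y,\ZZ)$ is zero if $m$ is odd, and torsion free if $m$ is even.
\end{prop}

In Section \ref{section: fixed} we describe the fixed loci and their Betti numbers. Section \ref{section: circle} collects the standard facts on circle actions that we use. In Section \ref{section: links} we prove Proposition \ref{proposition: sweep} and part (i) of Theorem \ref{theorem: main}. In Section \ref{section: orbit} we prove Proposition \ref{proposition: upper} and part (ii). Section \ref{section: cases} contains special cases and examples.

\section{Fixed Loci of Finite Subgroups}
\label{section: fixed}

We write $T=S^1$, and $C_a\subset T$ for the subgroup of order $a$. In the definition of a quasi-smooth system we allow $N=0$, $c=0$ and $n\le 0$. The action of the positive real numbers gives a $T$-equivariant diffeomorphism $X\setminus 0\cong L\times\mathbb{R}$.

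Let $V_a$, $W_a$, $X_a$, $L_a$ be the fixed loci of $C_a$, and put $Y_a=L_a/T$. By equivariance, $f$ restricts to a map $f_a\colon V_a\to W_a$, whose zero set is $X_a$. Notice that $n_a=\dim V_a-\dim W_a$.

\begin{lem}
\label{lemma: fixed}
Let $f$ be a quasi-smooth system.
\begin{enumerate}[(i)]
\item The link $L$ is empty if and only if $n\le 0$.
\item The system $f_a$ is quasi-smooth for every $a\ge 1$.
\item If $a\mid a'$ and $n_{a'}\ge 1$, then $n_a\ge n_{a'}$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $X$ contains $0$ and has dimension at least $n$ there, so $L$ is not empty if $n\ge 1$. Conversely, if $X\setminus 0$ is not empty, it is a complex manifold of dimension $n$ containing a one-dimensional orbit. This proves (i).

At a nonzero point of $X_a$, the differential of $f$ is a surjection $V\to W$ of representations of $C_a$. It remains surjective on invariants, which gives (ii). Finally (iii) follows from (i), (ii) and the inclusion $L_{a'}\subset L_a$.
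\end{proof}

The next formula is a routine application of the orbifold Gauss--Bonnet theorem. We include it to make Theorem \ref{theorem: main} explicit. Put $\varepsilon_a=0$ if $n_a\le 0$. If $n_a\ge 1$, let $\varepsilon_a$ be the coefficient of $h^{n_a-1}$ in the power series
\[
\prod_{a\mid w_i}\frac{1+w_ih}{w_i}\cdot\prod_{a\mid d_j}\frac{d_j}{1+d_jh}.
\]

\begin{prop}
\label{proposition: betti}
Let $\varphi$ be Euler's function. If $n_a\ge 1$, then
\[
b_a=(-1)^{n_a-1}\Big(\sum_{k\ge 1}\varphi(k)\,\varepsilon_{\lcm(a,k)}-n_a\Big).
\]
\end{prop}

\begin{proof}
The sum is finite, since $\varepsilon_a=0$ unless $a$ divides a weight. By the Euler sequence and the normal sequence, $\varepsilon_a$ is the top Chern number of the orbifold $[(X_a\setminus 0)/\CC^*]$. Let $Y^{(s)}\subset Y$ be the set of orbits with stabilizer of order exactly $s$. The Gauss--Bonnet theorem \cite{Sat57} reads $\varepsilon_a=\sum_{a\mid s}\chi(Y^{(s)})/s$. Since $\sum_{k\mid s}\varphi(k)=s$, the sum in the statement equals $\sum_{a\mid s}\chi(Y^{(s)})=\chi(Y_a)$. On the other hand, the description of the rational cohomology recalled in the introduction gives $\chi(Y_a)=n_a+(-1)^{n_a-1}b_a$.
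\end{proof}

All the remaining statements can be checked one prime at a time. Until the end of Section \ref{section: orbit}, we fix a prime $p$ and take coefficients in $\Lambda=\ZZ_{(p)}$. Accordingly $P$, $M$, $D^m$ and $G_m$ are replaced by their localizations at $p$. We write $D^m(f)$, $G_m(f)$, and so on, when the system has to be specified.

Our proofs are by induction on
\[
r(f)=\#\{k\ge 1 : n_{p^k}\ge 1\}.
\]
By Lemma \ref{lemma: fixed}, we have $r(f)=0$ if and only if $n_p\le 0$. Suppose $n_p\ge 1$. We denote by $f'$ the map $f_p$ with all weights and degrees divided by $p$. It is a quasi-smooth system with link $L_p$, and the circle acting on it is $T'=T/C_p$. The fixed locus of order $p^k$ for $f'$ is the fixed locus of order $p^{k+1}$ for $f$. Therefore $r(f')=r(f)-1$.

For a finite abelian $p$-group $A$, let $\col(A)$ be the multiset of the numbers $\dim_{\FF_p}p^{i}A/p^{i+1}A$ for $i\ge 0$, where zeros are discarded. These are the columns of the partition which describes $A$, so they determine $A$. In these terms, the definition of $G_m$ says that $\col(G_m)$ consists of
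\begin{enumerate}[(a)]
\item the numbers $b_{p^k}$, for those $k\ge 1$ with $1\le n_{p^k}<m$ and $n_{p^k}\equiv m \bmod 2$,
\item if $m$ is odd, the number $1$ repeated $v_p(\delta)$ times.
\end{enumerate}
Here $v_p$ is the $p$-adic valuation. If $n_p\ge 1$, it follows that $G_m(f)=G_m(f_p)$ and
\begin{equation}
\label{equation: recursion}
\col(G_m(f))=
\begin{cases}
\col(G_m(f'))\sqcup\{b_p\} & \text{if } n_p<m \text{ and } n_p\equiv m \bmod 2,\\
\col(G_m(f')) & \text{otherwise.}
\end{cases}
\end{equation}

\section{Equivariant Cohomology of Circle Actions}
\label{section: circle}

In this section $A$ is a $T$-space or a pair of $T$-spaces. We write $H_T^*(A)$ for the cohomology of the Borel construction $ET\times_TA$, and $H^T_*(A)$ for its homology. The former is a module over $H^*(BT)=\Lambda[u]$, where $u$ has degree $2$.

Let $\alpha\colon T\times A\to A$ be the action, and $\theta$ the positive generator of $H^1(T)$. The operator $\sigma\colon H^i(A)\to H^{i-1}(A)$ is defined by
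\[
\alpha^*x=1\times x+\theta\times\sigma(x).
\]
It is natural for equivariant maps, and it is a graded derivation for the cup product. The Serre spectral sequence
\begin{equation}
\label{equation: serre}
E_2=\Lambda[u]\otimes H^*(A)\ \Longrightarrow\ H_T^*(A)
\end{equation}
is a spectral sequence of $\Lambda[u]$-modules, and $d_2(x)=\pm u\,\sigma(x)$ for $x\in H^*(A)$. Indeed, $d_2$ can be computed over the $2$-skeleton $S^2\subset BT$, where the clutching map of the Borel construction is $\alpha$. We call $\Lambda[u]\otimes H^i(A)$ the row $i$.

Suppose that $C_p$ acts trivially on $A$. Then $T'=T/C_p$ acts on $A$, and we denote by $\sigma'$ and $u'$ the corresponding operator and class. As $T\to T'$ has degree $p$, we have
\begin{equation}
\label{equation: rescale}
\sigma=p\,\sigma'.
\end{equation}
There is a natural map $\beta\colon H^*_{T'}(A)\to H_T^*(A)$. On the $E_2$-terms it sends $(u')^j\otimes x$ to $p^ju^j\otimes x$.

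Every smooth $T$-manifold has the structure of a finite dimensional $T$-CW complex, which is finite if the manifold is compact, see \cite{Ill83}. The fixed locus of $C_p$ is then a subcomplex. We use localization in the following form.

\begin{lem}
\label{lemma: localization}
Let $A$ be a finite dimensional $T$-CW complex, and $A_p$ the fixed locus of $C_p$. Then the map $H^i(A/T,A_p/T)\to H_T^i(A,A_p)$ is an isomorphism for all $i$. In particular, $H^i_T(A)\to H_T^i(A_p)$ is an isomorphism for large $i$. If all stabilizers are finite, then $H_T^i(A,\QQ)=0$ for large $i$.
\end{lem}

\begin{proof}
A cell outside $A_p$ has the form $T/C\times D^k$, where $C$ is finite of order prime to $p$. The Borel construction of $T/C$ is $BC$, which is acyclic over $\Lambda$. The first claim follows by induction over the skeleta. The last claim is proved in the same way, as $BC$ is acyclic over $\QQ$ for every finite $C$.
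\end{proof}

\section{Homology of Links}
\label{section: links}

In this section we prove Proposition \ref{proposition: sweep}. Let $C_f$ be the mapping cylinder of $f\colon V\setminus X\to W\setminus 0$. We consider the pair of $T$-spaces
\[
Z(f)=(C_f,\ V\setminus X).
\]
Its fixed locus under $C_p$ is $Z(f_p)$. We apply Lemma \ref{lemma: localization} to the manifolds $V\setminus X$ and $W\setminus 0$ and use the five lemma. For large $i$ we obtain
\begin{equation}
\label{equation: localization}
H_T^i(Z(f))\cong H_T^i(Z(f_p)),\qquad H^i_T(Z(f),\QQ)=0.
\end{equation}
We need three lemmas.

\begin{lem}
\label{lemma: two degrees}
Suppose $n\ge 1$. Then $H^{2c+n-1}(Z(f))\cong P$ and $H^{2c+n}(Z(f))\cong M$, compatibly with $\sigma$. The other cohomology groups of $Z(f)$ vanish.
\end{lem}

\begin{proof}
The submanifold $X\setminus 0$ of $V\setminus 0$ has real codimension $2c$, and its Thom class is the pullback under $f$ of the generator of $H^{2c}(W,W\setminus 0)$. This class is killed by $\sigma$ for degree reasons. Hence the Thom isomorphism
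\[
H^j(L)\cong H^{j+2c}(V\setminus 0,\ V\setminus X)
\]
commutes with $\sigma$.

Consider the exact sequence of the triple $(V,V\setminus 0,V\setminus X)$. The cohomology of $(V,V\setminus 0)$ is $\Lambda$, placed in degree $2N$. The connecting map $H^{2n-1}(L)\to H^{2N}(V,V\setminus 0)$ is, up to sign, evaluation on $[L]$, and it is surjective. Thus $H^{j+2c}(V,V\setminus X)$ equals $H^j(L)$ for $j\ne 2n-1$, and equals the kernel of this evaluation for $j=2n-1$.

Since $V$ and $W$ are contractible, the mapping cylinder of $f\colon V\to W$, together with its subspaces $C_f$ and $V\setminus X$, gives an exact sequence
\[
H^i(W,W\setminus 0)\xrightarrow{f^*}H^i(V,V\setminus X)\to H^i(Z(f))\to H^{i+1}(W,W\setminus 0)\xrightarrow{f^*}\cdots.
\]
The map $f^*$ sends the generator to $1\in H^0(L)$, so it is injective. Therefore $H^{*+2c}(Z(f))$ is obtained from $H^*(L)$ by dividing by $\Lambda\cdot 1$ in degree $0$, and passing to the kernel of evaluation on $[L]$ in degree $2n-1$. Apart from the Thom isomorphism, this identification only uses equivariant maps of pairs, so it respects $\sigma$. By Hamm's connectivity theorem and Poincar\'e duality, the only groups left are $P$ and $M$.
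\end{proof}

\begin{lem}
\label{lemma: positive}
Suppose $n\ge 1$. Then $\Ker\sigma=\Tors M$, the group $\Coker\sigma$ is finite, and $H_T^{m-1}(Z(f))\cong D^m(f)$ for large $m$.
\end{lem}

\begin{proof}
By Lemma \ref{lemma: two degrees}, the spectral sequence \eqref{equation: serre} for $Z(f)$ has two adjacent rows, and its only differential is $\pm u\sigma$. The two rows contribute to total degrees of opposite parity. So for large $i$, the group $H_T^i(Z(f))$ is $\Ker\sigma$ if $i\equiv n\bmod 2$, and $\Coker\sigma$ otherwise. The same computation over $\QQ$ and \eqref{equation: localization} show that both groups are finite. As $P$ is torsion free, $\Ker\sigma=\Tors M$.
\end{proof}

\begin{lem}
\label{lemma: nonpositive}
Suppose $n\le 0$, and let $m$ be large. Then $H_T^{m-1}(Z(f))$ is zero for $m$ even. For $m$ odd, it is cyclic of order $p^v$ with $v=\sum_jv_p(d_j)-\sum_iv_p(w_i)$.
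\end{lem}

\begin{proof}
Here $X=\{0\}$. By the Gysin sequence,
\[
H_T^*(W\setminus 0)=\Lambda[u]/(d_1\cdots d_c\,u^c),\qquad H_T^*(V\setminus 0)=\Lambda[u]/(w_1\cdots w_N\,u^N).
\]
This remains correct if $c=0$ or $N=0$. The map $f^*$ between these rings is a homomorphism of $\Lambda[u]$-algebras, hence it is surjective, and $H_T^*(Z(f))$ is its kernel. In large even degree it is a surjection $\Lambda/(d_1\cdots d_c)\to\Lambda/(w_1\cdots w_N)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition: sweep}]
The equality $\Ker\sigma=\Tors M$ is in Lemma \ref{lemma: positive}. For $m\ge n+1$, both $D^m$ and $G_m$ depend only on the parity of $m$, because $n_q\le n$ for all $q$. We may therefore take $m$ large. By Lemma \ref{lemma: positive} and \eqref{equation: localization},
\[
D^m(f)\cong H_T^{m-1}(Z(f_p)).
\]

We first treat the case $r(f)=0$. Then $n_{p^k}\le 0$ for all $k\ge 1$, and Lemma \ref{lemma: nonpositive} applies to $f_p$. The exponent appearing there is
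\[
\sum_jv_p(d_j)-\sum_iv_p(w_i)=-\sum_{k\ge 1}n_{p^k}=v_p(\delta).
\]
Hence $D^m(f)\cong\Lambda/(\delta_m)=G_m(f)$.

Next suppose $r(f)\ge 1$. By Lemma \ref{lemma: positive} for $f_p$, we have $D^m(f)\cong D^m(f_p)$. Let $P$ and $M$ now be the groups attached to $L_p$, so that $P$ has rank $b_p$. By \eqref{equation: rescale}, the operator of $f_p$ is $p\sigma'$, where $\sigma'\colon M\to P$ is the operator of $f'$.

If $m\not\equiv n_p\bmod 2$, then $D^m(f_p)=\Tors M=D^m(f')$. If $m\equiv n_p\bmod 2$, then $D^m(f_p)=P/p\sigma'(M)$. In this case
\[
D^m(f_p)/pD^m(f_p)\cong\FF_p^{\,b_p},\qquad pD^m(f_p)\cong P/\sigma'(M)=D^m(f'),
\]
and so $\col(D^m(f_p))=\col(D^m(f'))\sqcup\{b_p\}$. By induction $D^m(f')\cong G_m(f')$. Comparing with \eqref{equation: recursion}, we get $D^m(f)\cong G_m(f)$ in both cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: main} (i)]
By Poincar\'e duality, $H_{n-1}(L)\cong H^n(L)=M$. By Proposition \ref{proposition: sweep}, its torsion subgroup is $D^{n+1}\cong G_{n+1}$.
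\end{proof}

\section{Cohomology of Weighted Complete Intersections}
\label{section: orbit}

\subsection{Above the Middle Degree}
In this subsection we use duality on the part of $Y$ where the stabilizers have order prime to $p$.

\begin{proof}[Proof of Proposition \ref{proposition: upper}]
We argue by induction on $r(f)$. If $n=1$, then $Y$ is finite and there is nothing to prove. Let $n\ge 2$. If $n_p=n$, then $L_p=L$ because $L$ is connected, and we can replace $f$ by $f'$. So we assume $n_p<n$.

Put $U=L\setminus L_p$. The space $U/T$ is a complex orbifold of dimension $n-1$ whose local groups have order prime to $p$. It satisfies Poincar\'e duality over $\Lambda$, and its homology is $H^T_*(U)$. Hence
\begin{equation}
\label{equation: duality}
H^m(Y,Y_p)\cong H^T_{2n-2-m}(U).
\end{equation}

We first show that $H^T_j(U)\to H_j^T(L)$ is injective for $j\le n-2$. Notice that $H_j^T(L)=H_j(BT)$ in this range, because $L$ is $(n-2)$-connected. We may assume that $L_p$ is not empty. Its normal bundle in $L$ is complex, of rank $e=n-n_p\ge 1$, so there is an exact sequence
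\[
H^T_{j+1}(L)\xrightarrow{\ \gamma\ }H^T_{j+1-2e}(L_p)\to H_j^T(U)\to H_j^T(L).
\]
We have $j+1-2e\le n_p-1-e\le n_p-2$. Therefore the target of $\gamma$ is $H_{j+1-2e}(BT)$. It vanishes unless $j+1-2e=2a\ge 0$. In that case it is $\Lambda$, and $\gamma$ is evaluation on the class $u^a[L_p]\in H_T^{j+1}(L)$, where $[L_p]$ is the image of the equivariant Thom class.

Choose $x\in L_p$. It gives a restriction map $H_T^*(L,\FF_p)\to H^*(BC_p,\FF_p)$, which takes $[L_p]$ to the Euler class of the normal representation at $x$. This representation has no nonzero invariants. So $u^a[L_p]$ restricts to a nonzero multiple of $u^{a+e}$, which is nonzero in $H^*(BC_p,\FF_p)$. Since $H_j^T(L)$ is torsion free, we have $H_T^{j+1}(L,\FF_p)=\operatorname{Hom}(H^T_{j+1}(L),\FF_p)$. Thus $\gamma$ is nonzero modulo $p$, and hence surjective. This proves the injectivity.

By \eqref{equation: duality}, for $m\ge n$ the group $H^m(Y,Y_p)$ is zero if $m$ is odd and torsion free if $m$ is even. The same holds for $H^m(Y_p)$ when $m\ge n-1$. Indeed, either $Y_p$ is empty, or the induction hypothesis applies to $f'$, and $n-1\ge n_p$. The proposition now follows from the exact sequence
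\[
H^{m-1}(Y_p)\to H^m(Y,Y_p)\to H^m(Y)\to H^m(Y_p).\qedhere
\]
\end{proof}

\subsection{Up to the Middle Degree}
In this subsection we compare the equivariant cohomology of the cone $X$ with the cohomology of its orbit space.

For a pointed finite $T$-CW complex $A$, let $K_T^m(A)$ be the reduced cohomology in degree $m+1$ of the mapping cone of $ET_+\wedge_TA\to A/T$. We take for $A$ the one-point compactification $X^+$, based at infinity. If $n\ge 1$, then $X^+$ is the suspension of $L$ and $X^+/T$ is the suspension of $Y$, so we have an exact sequence
\begin{equation}
\label{equation: comparison}
\tH^{m-1}(Y)\to\tH_T^m(X^+)\to K_T^m(X^+)\to\tH^m(Y)\to\tH^{m+1}_T(X^+).
\end{equation}
For any quasi-smooth system we define
\[
F^m(f)=\Tors K^m_T(X^+).
\]
By the first assertion of Lemma \ref{lemma: localization}, restriction gives $K_T^m(X^+)\cong K_T^m(X_p^+)$. Hence in every degree
\begin{equation}
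\label{equation: F}
F^m(f)\cong F^m(f_p).
\end{equation}

For $n\ge 1$, the group $\tH^i(X^+)=\tH^{i-1}(L)$ vanishes for $i<n$. So the spectral sequence \eqref{equation: serre} gives
\begin{equation}
\label{equation: low}
\tH_T^i(X^+)=
\begin{cases}
0 & \text{if } i<n,\\
P & \text{if } i=n,\\
\Ker(\sigma\colon H^n(L)\to P) & \text{if } i=n+1.
\end{cases}
\end{equation}

The next lemma describes the higher degrees. In its last part $C_p$ acts trivially on $V$ and $W$, so that $f=f_p$, and we write $D'$ and $D$ for the groups $D^m(f')$ and $D^m(f)$ with $m$ odd. We denote by
\[
[p^j]\colon D'\longrightarrow D
\]
the map induced by multiplication by $p^j$. For $n$ even it is an endomorphism of $\Tors M$, defined for $j\ge 0$. For $n$ odd it is a map $P/\sigma'(M)\to P/p\sigma'(M)$, defined for $j\ge 1$. In both cases
\begin{equation}
\label{equation: image}
[p^j](p^sD')=p^{s+j}D\qquad\text{for all } s\ge 0.
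\end{equation}

\begin{lem}
\label{lemma: cone}
Suppose $n\ge 1$ and $m\ge n+1$.
\begin{enumerate}[(i)]
\item If $m$ is even, then $\Tors\tH_T^m(X^+)\cong D^m$.
\item If $m$ is odd and $m<2n$, then $\tH_T^m(X^+)=D^m$. If $m$ is odd and $m>2n$, then $\tH^m_T(X^+)=D^m/\langle g\rangle$ for an element $g$ which does not depend on $m$.
\item Suppose $f=f_p$. For odd $m<2n$, the map $\beta\colon\tH^m_{T'}(X^+)\to\tH_T^m(X^+)$ equals $[p^{\lfloor(m-n)/2\rfloor}]$. The elements $g'$ and $g$ attached to $f'$ and $f$ can be chosen so that $g=[p^{\lceil n/2\rceil}]g'$.
\end{enumerate}
\end{lem}

\begin{proof}
We first assume $n\ge 2$. The spectral sequence \eqref{equation: serre} for $(X^+,\infty)$ has the three rows $n$, $n+1$ and $2n$, with coefficient groups $P$, $M$ and $\Lambda z=H^{2n-1}(L)$. The differential from row $n+1$ to row $n$ is $\pm u\sigma$. In total degree $m\ge n+1$, the cohomology of these two rows is
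\[
u^{\lfloor(m-n)/2\rfloor}D^m.
\]
The class $z$ has even degree, so it supports at most one differential, namely the one to the odd row among $n$ and $n+1$. Its value has total degree $2n+1$, and we write it as $u^{\lceil n/2\rceil}g$ with $g\in D^{2n+1}$. (For $n=2$ this differential is $d_2$, and $g\in\Ker\sigma$ because $d_2^2=0$.) By linearity, $u^iz$ is mapped to $u^{i+\lceil n/2\rceil}g$.

An odd total degree meets only one row, which gives (ii). In even degree, the finite group $D^m$ is a subgroup of $\tH_T^m(X^+)$, and the quotient embeds in the torsion free row $2n$. This gives (i). The map of spectral sequences induced by $\beta$ fixes $z$, and multiplies by $p^j$ in the column of $u^j$. This gives (iii).

Now let $n=1$. There are two rows, with coefficient groups $P$ and $H^1(L)=M\oplus\Lambda z$, where $z$ takes the value $1$ on $[L]$. In even degree $\tH_T^m(X^+)$ is a subgroup of $H^1(L)$, hence torsion free, and $D^m=\Tors M=0$. In odd degree $m\ge 3$ it is $P/\sigma(H^1(L))=D^m/\langle g\rangle$, where $g$ is the class of $\sigma(z)$. Finally $g=[p]g'$ by \eqref{equation: rescale}.
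\end{proof}

\begin{lem}
\label{lemma: F}
Suppose $n\ge 1$.
\begin{enumerate}[(i)]
\item If $1\le m\le n-1$, then $F^m(f)\cong\Tors H^m(Y)$.
\item If $m\ge n+1$ is even, then $F^m(f)\cong D^m(f)$.
\item If $m\ge n+1$ is odd, then $F^m(f)\cong D^m(f)/\Gamma^m(f)$. Here $\Gamma^m(f)$ is the image of $H^{m-1}(Y)$ in $\tH^m_T(X^+)=D^m$ when $m<2n$, and $\Gamma^m(f)=\langle g\rangle$ when $m>2n$.
\item If $f=f_p$ and $m\le n$, then $F^m(f)\cong F^m(f')$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the exact sequence \eqref{equation: comparison} throughout.

(i) By \eqref{equation: low}, the second term vanishes and the last term is torsion free.

(ii) By Proposition \ref{proposition: upper}, the first term vanishes and the fourth term is torsion free. So the second and the third term have the same torsion, which is given by Lemma \ref{lemma: cone}.

(iii) By Proposition \ref{proposition: upper}, the fourth term vanishes. So $K^m_T(X^+)$ is the cokernel of the first map, whose target is given by Lemma \ref{lemma: cone}. If $m>2n$, the first term vanishes because $Y$ has real dimension $2n-2$.

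(iv) The sequence for $T'$ maps to the sequence for $T$, by the identity on the cohomology of $Y$. By \eqref{equation: low} and \eqref{equation: rescale}, the map $\beta$ is an isomorphism in degrees at most $n+1$. We conclude by the five lemma.
\end{proof}

\begin{prop}
\label{proposition: F}
For a quasi-smooth system with $n\ge 1$, we have $F^m(f)\cong G_m/s_mG_m$ for every $m\ge 1$.
\end{prop}

\begin{proof}
Fix $m$, and write $s(f)=v_p(s_m)$. We argue by induction on $r(f)$.

If $r(f)=0$, then $s(f)=0$, so the right hand side is zero. On the other hand $X_p^+$ consists of two fixed points, and $K^*_T(X_p^+)=\Lambda[u]/\Lambda$ is torsion free. Hence $F^m(f)=0$ by \eqref{equation: F}.

Suppose $r(f)\ge 1$. None of $F^m(f)$, $G_m(f)$ and $s(f)$ changes when $f$ is replaced by $f_p$. So we may assume $f=f_p$, and then $n=n_p$. There are three cases.

If $m\le n$, the prime power $q=p$ contributes neither to $G_m$ nor to $s_m$. Thus $G_m(f)\cong G_m(f')$ and $s(f)=s(f')$. The claim follows from Lemma \ref{lemma: F} (iv) and the induction hypothesis.

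If $m\ge n+1$ is even, then $F^m(f)\cong G_m(f)$ by Lemma \ref{lemma: F} (ii) and Proposition \ref{proposition: sweep}. Each element of $\col(G_m(f))$ comes from a power $q$ of $p$ with $2\le n_q\le m-2$, and such a $q$ contributes at least $1$ to $s(f)$. Therefore $p^{s(f)}G_m(f)=0$, and the claim holds.

Finally let $m\ge n+1$ be odd. Put $D'=D^m(f')$ and $D=D^m(f)$. By Lemma \ref{lemma: F} (iii), the induction hypothesis and Proposition \ref{proposition: sweep}, there is an abstract isomorphism
\[
D'/\Gamma^m(f')\cong D'/p^{s(f')}D'.
\]
The left hand side is thus killed by $p^{s(f')}$, which means that $p^{s(f')}D'\subset\Gamma^m(f')$. These two subgroups have the same index in the finite group $D'$, so they are equal. Put
\[
j=\min\big(\lfloor(m-n)/2\rfloor,\ \lceil n/2\rceil\big)=s(f)-s(f').
\]
We claim that $\Gamma^m(f)=[p^j]\,\Gamma^m(f')$. If $m<2n$, then $j=\lfloor(m-n)/2\rfloor$, and the map $H^{m-1}(Y)\to\tH_T^m(X^+)$ is the corresponding map for $T'$ followed by $\beta=[p^j]$. If $m>2n$, then $j=\lceil n/2\rceil$ and $g=[p^j]g'$. In both cases we used Lemma \ref{lemma: cone} (iii). By \eqref{equation: image} we obtain $\Gamma^m(f)=p^{s(f)}D$. Since $D\cong G_m(f)$, Lemma \ref{lemma: F} (iii) finishes the proof.
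\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: main} (ii)]
For $m\le n-1$ we combine Lemma \ref{lemma: F} (i) with Proposition \ref{proposition: F}. For $m\ge n$ the statement is Proposition \ref{proposition: upper}.
\end{proof}

\section{Special Cases}
\label{section: cases}

In this section we return to integer coefficients.

\subsection{Case of Homotopy Spheres}
For $n\ge 3$ the link is simply connected, so it is a homotopy sphere exactly when $H_{n-1}(L,\ZZ)=0$. Theorem \ref{theorem: main} (i) gives the following numerical criterion.

\begin{cor}
Let $f$ be a quasi-smooth system with $n\ge 3$. Its link is a homotopy sphere if and only if the following conditions hold:
\begin{enumerate}[(i)]
\item $b=0$,
\item $b_q=0$ for every prime power $q$ such that $n_q\ge 1$ and $n-n_q$ is odd,
\item if $n$ is even, no prime power divides more degrees than weights.
\end{enumerate}
\end{cor}

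\subsection{Case of Hypersurfaces}
Let $c=1$, and let $f$ have degree $d$, with $w_i<d$ for all $i$ and $N\ge 3$. We recall Orlik's formula. Write $d/w_i=u_i/v_i$ in lowest terms. For $I\subset\{1,\dots,N\}$ put
\[
\kappa(I)=\sum_{J\subset I}(-1)^{|I|-|J|}\,\frac{\prod_{i\in J}u_i/v_i}{\lcm(u_i : i\in J)},
\]
so that $\kappa(\varnothing)=1$. Define numbers $c(I)$ for the proper subsets $I$ by the conditions
\begin{equation}
\label{equation: orlik}
\prod_{J\subset I}c(J)=\gcd(u_i : i\notin I).
\end{equation}
Let $t_j$ be the product of $c(I)$ over all $I$ with $N-|I|$ odd and $\kappa(I)\ge j$.

\begin{cor}
\label{corollary: orlik}
The torsion subgroup of $H_{N-2}(L,\ZZ)$ is isomorphic to $\bigoplus_{j\ge 1}\ZZ/(t_j)$.
\end{cor}

\begin{proof}
Put $I_q=\{i : q\mid w_i\}$. We first show that $c(I)$ is the product of $p(q)$ over the prime powers $q\mid d$ with $I_q=I$. Indeed, for a prime $p$ and a proper subset $I$, the number of $k$ with $1\le k\le v_p(d)$ and $I_{p^k}\subset I$ is the minimum of $\max(0,v_p(d)-v_p(w_i))$ over $i\notin I$. This is the $p$-adic valuation of the right hand side of \eqref{equation: orlik}. Therefore $t_j$ is the product of $p(q)$ over all $q\mid d$ with $N-|I_q|$ odd and $\kappa(I_q)\ge j$.

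Next we compare with $G_{n+1}$. If $q\nmid d$, then $X_q=V_q$. So $n_q\ge 0$, the link $L_q$ is a sphere or empty, and $q$ contributes nothing. Let $q\mid d$. Then $n_q=|I_q|-1$ and $n-n_q=N-|I_q|$. If $|I_q|\ge 2$, then $b_q=\kappa(I_q)$ by the formula of Milnor and Orlik \cite{MO70}. If $I_q=\{i\}$, then $n_q=0$, so $X_q=\{0\}$ and $f$ contains a power of the $i$-th variable. Hence $w_i\mid d$ and $\kappa(I_q)=0$. If $I_q$ is empty, then $n_q=-1$ and $\kappa(I_q)=1$, and on both sides $q$ contributes a factor $p(q)$ to the first summand exactly when $n$ is even.
\end{proof}

\subsection{Case of Codimension Two}
We end with three examples.

\textbf{(A surface singularity)} Take the equations $xt+y^2=x^3+yt+z^2=0$. The variables $x,y,z,t$ have weights $6,8,9,10$, and the degrees are $16,18$. We have $n=2$ and $b=0$. The nonzero numbers $n_q$ are $n_2=n_3=n_5=1$ and $n_{16}=-1$, with $b_2=1$ and $b_3=b_5=0$. Hence $\delta=2$, $e_{3,1}=2$, and $H_1(L,\ZZ)\cong\ZZ/4$. Here the factor $\delta$ enlarges an existing cyclic summand.

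\textbf{(A Fano threefold)} Let $Y$ be a general complete intersection of degrees $12,14$ in $\PP(2,3,4,5,6,7)$, which is quasi-smooth, see \cite{IF00}. We have $n=4$. The nonzero numbers $n_q$ are $n_2=n_3=n_5=1$, and the sets $Y_2,Y_3,Y_5$ consist of $7,2,1$ points respectively. Since $\varepsilon_1=-1129/30$, we get $\chi(Y)=-32$ and $b=36$. Moreover $\delta=1$ and $s_3=30$. Therefore
\[
H_3(L,\ZZ)\cong H^3(Y,\ZZ)\cong\ZZ^{36}\oplus\ZZ/6\oplus(\ZZ/2)^5.
\]

\textbf{(A fivefold singular along a curve)} Let $Y$ be a general complete intersection of degrees $4,4$ in $\PP(1,1,1,1,2,2,2,2)$. Then $n=6$, and $Y_2$ is an elliptic curve, so $n_2=b_2=2$. As $n_4=-2$, we have $\delta=4$. Thus $G_3=G_5=G_7=\ZZ/4$ and $G_4=(\ZZ/2)^2$, while $s_3=1$ and $s_4=s_5=2$. The torsion of $H_5(L,\ZZ)$ is $\ZZ/4$. The only torsion in the cohomology of $Y$ is $(\ZZ/2)^2$ in degree $4$ and $\ZZ/2$ in degree $5$.

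\end{document}
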